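\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathsf{D}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Shock formation for the Buckley--Leverett system]{On shock formation for the multidimensional Buckley--Leverett and related systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-phase flow in a porous medium without capillarity, in any dimension $d\geq2$, allowing gravity and a heterogeneous permeability. The velocity given by Darcy's law is no smoother than the saturation. The nonlocal coupling, which causes viscous fingering, is therefore of the same order as the nonlinear steepening.

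We prove that shocks form from open sets of smooth periodic data, with no symmetry, no smallness of the amplitude and no condition on the mobility ratio. We obtain the shock time to leading order, the blow-up rate and, in the nondegenerate case, a cube-root profile at a single point. As consequences, the breaking of every planar wave is stable under multidimensional perturbations, and open sets of shock-forming data lie arbitrarily close, in $C^{1/3}$, to every genuinely nonlinear smooth state.
\end{abstract}
\maketitle

\section{Introduction}

We consider the Buckley--Leverett system
\begin{equation}\label{BL}
\begin{aligned}
&\phi\,\partial_ts+\dv\big(f(s)v+g(s)K\mathbf e\big)=0,\\
&v=-\lambda(s)K\big(\nabla p-\rho(s)\mathbf e-\mathbf d\big),\qquad \dv v=0,
\end{aligned}
\end{equation}
on $\T^d=(\R/\mathbb Z)^d$, $d\geq2$. It describes two immiscible incompressible fluids in a medium of porosity $\phi(x)>0$ and positive definite permeability $K(x)$. The unknowns are the saturation $s$, the total velocity $v$ and the periodic part $p$ of the pressure. The function $f$ is the fractional flow, $\lambda>0$ is the total mobility, $g$ and $\rho$ account for gravity in the direction $\mathbf e$, and $-\mathbf d$ is the imposed mean pressure gradient.

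It costs nothing to treat the more general system
\begin{equation}\label{main}
\begin{aligned}
&\partial_ts+b\cdot\nabla s=c(x,s),&& b=a(x,s)v+h(x,s),\\
&v=k(x,s)-A(x,s)\nabla p,&& \dv v=0.
\end{aligned}
\end{equation}
Here the scalars $a,c$, the vectors $h,k$ and the symmetric positive definite matrix $A$ are arbitrary smooth functions on $\T^d\times\R$. For \eqref{BL} one has $a=f'/\phi$ and $A=\lambda K$. Smoothly distributed wells are included, by subtracting a fixed vector field from $v$. So is Otto's relaxation \cite{O} of the incompressible porous media (IPM) equation, for which $a=1$, $h=2se_1$, $c=0$, $A=I$, $k=-se_1$.

For planar solutions in a homogeneous medium the normal velocity is constant, and \eqref{BL} is a scalar conservation law. The breaking of these solutions goes back to Buckley and Leverett \cite{BL}. Does it survive when the symmetry is broken?

The difficulty is that the map $s\mapsto v$ is nonlocal and of order zero. If $s$ is perturbed by $\dot s$, the velocity changes by some $\dot v$ of the same size, and the linearized equation contains $a\dot v\cdot\nabla s$. This is the term behind the Saffman--Taylor instability \cite{ST}. It acts at the rate $\|\nabla s\|_{L^\infty}$, which is also the rate of steepening and is not integrable up to the shock. It is not harmless. For the IPM equation, where the flux is linear, the coupling alone can produce singularities from smooth data, as recently shown by Zheng \cite{Z} and Dai \cite{Da}.

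Local classical solutions of the reservoir model were constructed by Schroll and Tveito \cite{SchT}, and global entropy solutions of a regularized version by Coclite, Karlsen, Mishra and Risebro \cite{CKMR}. We use the local theory in the following standard form.

\begin{proposition}\label{local}
For $s_0\in C^\infty(\T^d)$, the system \eqref{main} has a unique maximal smooth solution, defined on $[0,T)$. If $T<\infty$, then $\|s\|_{C^1}+\|v\|_{C^1}$ is unbounded on $[0,T)$. Let $m\geq d+5$ and $t_1<T$. If smooth data converge to $s_0$ in $H^{m+1}$, then their solutions eventually exist on $[0,t_1]$ and converge to $s$ in $C([0,t_1];H^m)$.
\end{proposition}

Indeed, the energy estimate for the pressure gives $\|v\|_{H^m}\leq C(1+\|s\|_{H^m})$ and, for two solutions, $\|v-\tilde v\|_{L^2}\leq C\|s-\tilde s\|_{L^2}$. The constants depend on the solutions only through the $C^1$ norms of the saturations and velocities. The usual energy method \cite[Chapter 2]{M} then applies.

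Our aim is to answer the above question positively. To our knowledge, stable shock formation for \eqref{BL} has not been proved before in any dimension $d\geq2$.

Section 2 contains the main result, Theorem \ref{th:main}, which is a general criterion for shock formation, and its proof. In Section 3 we deduce that the breaking of planar waves is stable. In Section 4 we construct point shocks in an arbitrary heterogeneous medium.

\section{Shock formation without symmetry}

\subsection{Main result}

A smooth solution is said to form a shock at a finite time $T$ if $s$, $v$ and $\nabla p$ are bounded on $[0,T)\times\T^d$, while $\|\nabla s(t)\|_{L^\infty}\to\infty$ as $t\to T$.

Write $y=(y_1,y')$ and $\nabla'=(\partial_2,\dots,\partial_d)$. To a periodic function $\psi$ we associate
\[
X(y)=y+\psi(y)e_1,\qquad \mu=1+\partial_1\psi .
\]
When $\mu>0$, the map $X$ is a diffeomorphism of $\T^d$ with Jacobian $\mu$. We write the initial datum as $s_0=S_0\circ X_0^{-1}$, where $X_0$ and $\mu_0$ are associated with a function $\psi_0$. We denote by $b_0$ the field $b$ determined by $s_0$, and set
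\[
F_0=\mu_0\,(\dv b_0)\circ X_0 .
\]

\begin{theorem}\label{th:main}
\textup{(Rough version)} A sufficiently steep front which is compressed by the flow forms a shock, whatever its amplitude.

\textup{(Precise version)} For every $M\geq1$ there is an integer $m\geq d+5$, and then for every $M'$ a number $\delta_0>0$, with the following property. Let $\psi_0,S_0\in C^\infty(\T^d)$ satisfy the \textbf{size condition}
\begin{equation}\label{c1}
\|(\psi_0,S_0)\|_{C^4}\leq M,\qquad \|(\psi_0,S_0)\|_{H^m}\leq M',
\end{equation}
the \textbf{compression condition}
\begin{equation}\label{c2}
F_0\leq-1/M\quad\text{on}\quad\Omega:=\{\mu_0\leq1/M\},
\end{equation}
and the \textbf{steepness condition}
\begin{equation}\label{c3}
0<\delta:=\min\mu_0\leq\delta_0 .
\end{equation}
Then the solution of \eqref{main} with datum $s_0=S_0\circ X_0^{-1}$ forms a shock at a time $T\leq2M\delta$. Moreover the following hold, where $\sigma>0$ depends only on $d$, and $C$ only on $M$, $d$ and the coefficients.

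\textup{(i)} The shock time satisfies
\begin{equation}\label{time}
\big|\,T\max(-\dv b_0)-1\,\big|\leq C\delta^\sigma .
\end{equation}

\textup{(ii)} For $0\leq t<T$,
\begin{equation}\label{rate}
\frac{1}{C(T-t)}\leq\|\nabla s(t)\|_{L^\infty}\leq\frac{C}{T-t},\qquad
\|\nabla v(t)\|_{L^\infty}\leq\frac{C}{T-t}.
\end{equation}

\textup{(iii)} One has $s(t)=S(t)\circ X(t)^{-1}$ with $(\psi,S)\in C([0,T];C^2)$. The set $\Sigma=X(T,\{\mu(T)=0\})$ is nonempty, compact and of measure zero. As $t\to T$, $s(t)$ converges in $C^2_{\rm loc}(\T^d\setminus\Sigma)$.

\textup{(iv)} Assume in addition that $\Omega$ lies in a ball of radius less than $1/2$ on which $\nabla^2\mu_0\geq M^{-1}I$. Then $\Sigma$ is a single point $x_*$, $s$ stays bounded in $C^{1/3}$, and for some $c_*\neq0$,
\begin{equation}\label{cusp}
s(T,x_*+\xi e_1)-s(T,x_*)=c_*\,\xi^{1/3}(1+o(1))\quad\text{as }\xi\to0 .
\end{equation}
\end{theorem}

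\begin{remark}\label{open}
Fix $\psi_0$. If \eqref{c1} and \eqref{c2} hold with strict inequalities, they hold for all smooth data in an $H^m$-neighborhood of $s_0$. Sections 3 and 4 give wide classes of data satisfying the hypotheses.
\end{remark}

\begin{remark}
No sign or size condition is imposed on $\partial_sA$ or $\partial_sk$. The theorem thus covers displacements which are unstable to viscous or gravitational fingering. Their possible growth is taken into account by the choice of $m$, and we do not know whether $m$ can be taken independent of $M$. Parts \textup{(i)--(iii)} require no nondegeneracy of the minimum of $\mu_0$. We do not study the solution after time $T$.
\end{remark}

\begin{remark}
Let us compare with earlier work. For scalar conservation laws in several dimensions the characteristics are explicit; see for instance \cite{YZ}. Stable shock formation without symmetry was proved for quasilinear waves and compressible fluids in, among others, \cite{Al2,Ch,LS,BSV}. The closest result is that of Speck \cite{Sp}, who couples a transport equation to a symmetric hyperbolic subsystem, for data near simple plane waves. All these systems are local. Nonlocal perturbations of the one-dimensional Burgers equation are treated in \cite{SW,KSW,OP}, where the nonlocal term has order less than one. The IPM singularities mentioned above are of another kind: the solution in \cite{Z} converges in $C^\gamma$ for every $\gamma<1$.
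\end{remark}

\begin{remark}
The proof uses several known ideas. Coordinates with a vanishing Jacobian $\mu$, in which the highest derivatives are allowed to blow up, are as in \cite{Ch,Sp}. The function $\pi$ in Lemma \ref{le:ell} is Alinhac's good unknown \cite{Al1}. Controlling a nonlocal term by a Sobolev norm which grows like a power of the slope is done in \cite{SW,KSW}, and interpolation with such a norm is used in \cite{SW,BSV}. Lemma \ref{le:layer} adapts the regularity theory of laminates and composite materials \cite{CKV,LV,LN,DX} to a continuum of layers.
\end{remark}

\subsection{Proof of Theorem \ref{th:main}}

Constants denoted by $C$ depend only on $M$, $d$ and the coefficients. Constants $C_m$ may also depend on $m$, and constants $C'$ on $m$ and $M'$. The number $\delta_0\leq1/(2M)$ is chosen last. The letters $f,g$ now denote arbitrary functions.

Let $\eta$ solve $\partial_t\eta+b\cdot\nabla\eta=0$, where $\eta(0)$ is the first component of $X_0^{-1}$, lifted to $\R^d$. As long as $\partial_1\eta>0$, the map $x\mapsto(\eta,x')$ has an inverse $X=y+\psi(t,y)e_1$. The level sets of $\eta$ are the graphs $x_1=y_1+\psi(t,y_1,x')$, which we call leaves. Set
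\[
(S,V,P,G,B)=(s,v,p,\nabla p,b)\circ X,\qquad Y=(\psi,S),\qquad U=(V,G).
\]
In the variables $(t,y)$, the operators $\partial_t+b\cdot\nabla_x$ and $\nabla_x$ become
\[
D_t=\partial_t+B'\cdot\nabla',\qquad
\D=\big(\mu^{-1}\partial_1,\ \nabla'-\mu^{-1}(\nabla'\psi)\,\partial_1\big).
\]
The transport equations for $\eta$ and $s$ read
\begin{equation}\label{eqY}
D_t\psi=B_1,\qquad D_tS=c(X,S).
\end{equation}
Differentiating the first one in $y_1$ gives
\begin{equation}\label{eqmu}
D_t\mu+\mu\,\nabla'\cdot B'=F:=\mu\,(\dv b)\circ X .
\end{equation}
Since $\dv v=0$ and $a$ is a scalar,
\begin{equation}\label{F}
F=(\partial_sa\,V+\partial_sh)\cdot\big(\partial_1S,\ \mu\nabla'S-\partial_1S\,\nabla'\psi\big)
+\mu\,(V\cdot\nabla_xa+\dv_xh).
\end{equation}
Thus $F$ is a smooth function of $(y,Y,\nabla Y,V)$. It contains no derivative of $V$ and no negative power of $\mu$.

Define $w$ by $D_tw=-w\,\nabla'\cdot B'$ and $w(0)=1$, and put
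\begin{equation}\label{eqJ}
J=\mu/w,\qquad q(t)=\min_yJ(t,y),\qquad\text{so that}\quad D_tJ=F/w,\quad q(0)=\delta .
\end{equation}
The heart of the proof is to propagate, until $q$ vanishes, the bounds
\begin{align}
&\kappa(t):=\|Y-Y_0\|_{C^2}+\|w-1\|_{C^1}+\|J-\mu_0\|_{C^2}\leq\kappa_0,\label{B1}\\
&\|U\|_{C^j}\leq q^{-0.56(j-1/4)},\qquad j=1,2,3.\label{B2}
\end{align}
Here $\kappa_0\leq1/(4M)$ will be fixed after Lemma \ref{le:layer}. The three exponents in \eqref{B2} are $0.42$, $0.98$ and $1.54$. What matters is that the second one is less than $1$.

We will use twice Glaeser's inequality \cite{Gl}, an immediate consequence of Taylor's formula: a nonnegative function on a Euclidean space satisfies
\begin{equation}\label{glaeser}
|\nabla f|^2\leq2\|\nabla^2f\|_{L^\infty}f .
\end{equation}
Applying it to $J$ and writing $\mu=wJ$, we see that \eqref{B1} implies
\begin{equation}\label{slow}
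\mu\geq q/2,\qquad|\nabla\mu|\leq Cq^{-1/2}\mu .
\end{equation}

\subsubsection{Uniform estimates on the velocity}

The coefficient $A(x,s)$ has no uniform modulus of continuity as $q\to0$. It is, however, layered along the leaves, and this is enough.

\begin{lemma}\label{le:layer}
Let $\sigma_0=1/(4d+2)$. At any times $t,\tilde t$ at which \eqref{B1} holds,
\begin{align}
&\|U\|_{C^{1/4}}\leq C,\label{holder}\\
&|\D U|\leq C(q^{-1}+|\nabla U|),\label{DU}\\
&\|U(t)-U(\tilde t)\|_{L^\infty}\leq C\|Y(t)-Y(\tilde t)\|_{C^1}^{\sigma_0}.\label{cont}
\end{align}
\end{lemma}

\begin{proof}
Let $n=(\nabla'\psi)\circ X^{-1}$ be the slope of the leaves, and let
\[
z=(v_1-n\cdot v',\ \nabla'p+n\,\partial_1p),\qquad Z=z\circ X .
\]
With $\nu=(1,-\nabla'\psi)$ we have $G=(0,Z')+G_1\nu$ and $Z_1=\nu\cdot(k-AG)$. Since $\nu\cdot A\nu\geq1/C$, we can solve for $G_1$. Hence
\begin{equation}\label{UZ}
U\ \text{is a smooth function of}\ (y,Y,\nabla'\psi,Z),\ \text{affine in}\ Z .
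\end{equation}
We first show that $z$ is bounded in $C^{1/4}$. Put $N=1+\|\nabla p\|_{L^\infty}$, which is finite.

\emph{Step 1: the slope is H\"older continuous.} The difference of the heights of two leaves has a fixed sign and bounded second derivatives. By \eqref{glaeser},
\[
|n(x_1,x')-n(\tilde x_1,x')|\leq C|x_1-\tilde x_1|^{1/2}.
\]
Along a leaf, both $n$ and $x_1$ are uniformly Lipschitz functions of $x'$. Moving first along a leaf and then in the direction $e_1$, we obtain $\|n\|_{C^{1/2}}\leq C$.

\emph{Step 2: comparison with a laminate.} Fix $x_0$, let $n_0=n(x_0)$, and write $x=x_0+L\xi$ with $L\xi=(\xi_1+n_0\cdot\xi',\xi')$. In the variable $\xi$ the pressure equation is
\[
\dv(\tilde A\nabla p-\tilde k)=0,\qquad \tilde A=L^{-1}AL^{-T},\quad\tilde k=L^{-1}k .
\]
For $r\leq1$ let $Q_r=(-r,r)^d$, and let $\langle f\rangle_r$ be the square root of the mean of $|f|^2$ over $Q_r$.

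The leaves now have slope $n-n_0$. This is bounded everywhere, and is $O(r^{1/2})$ in $Q_{Cr}$. The leaf through $\xi\in Q_r$ therefore meets the axis $\xi'=0$ within distance $r_1=Cr^{3/2}$ of $(\xi_1,0)$. As $\eta$ increases along the axis,
\[
|\eta(\xi)-\eta(\xi_1,0)|\leq\eta(\xi_1+r_1,0)-\eta(\xi_1-r_1,0).
\]
The right side is bounded, and its integral over $|\xi_1|<r$ is at most $Cr_1$. Its mean square is thus at most $Cr^{1/2}$. Set $\bar A(\xi_1)=\tilde A(\xi_1,0)$ and $\bar k(\xi_1)=\tilde k(\xi_1,0)$. Since $s=S(\eta,x')$ with $S$ Lipschitz, we get
\begin{equation}\label{osc}
\langle\tilde A-\bar A\rangle_r+\langle\tilde k-\bar k\rangle_r\leq Cr^{1/4}.
\end{equation}

For a function $u$ put $\mathcal Zu=((\bar A\nabla u)_1,\nabla'u)$. Then $|\mathcal Zu|$ and $|\nabla u|$ are comparable. If $\dv(\bar A\nabla\bar u)=0$ in $Q_r$, then
\begin{equation}\label{lam}
r\|\nabla\mathcal Z\bar u\|_{L^\infty(Q_{r/2})}\leq C\langle\nabla\bar u\rangle_r .
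\end{equation}
To see this, take $r=1$. All the derivatives $(\nabla')^j\bar u$ solve the same equation, so Caccioppoli's inequality bounds $(\nabla')^j\mathcal Z\bar u$ in $L^2(Q_{1/2})$ for each $j$. The equation gives
\[
|\partial_1(\nabla')^j\mathcal Z\bar u|\leq C|(\nabla')^{j+1}\mathcal Z\bar u| .
\]
Sobolev's inequality in $\xi_1$ and then in $\xi'$ bounds $\nabla'\mathcal Z\bar u$ pointwise. The last inequality with $j=0$ then gives \eqref{lam}.

\emph{Step 3: decay of the oscillation.} Let $\zeta$ be the mean of $\mathcal Zp-\bar k_1e_1$ over $Q_r$, and let
\[
\omega(r)=\langle\mathcal Zp-\bar k_1e_1-\zeta\rangle_r .
\]
There is a function $l=\zeta'\cdot\xi'+l_1(\xi_1)$ with $\mathcal Zl=\zeta+\bar k_1e_1$. It solves $\dv(\bar A\nabla l-\bar k)=0$. The difference $u=p-l$ satisfies $\langle\mathcal Zu\rangle_r=\omega(r)$ and
\[
\dv(\bar A\nabla u)=\dv\big((\bar A-\tilde A)\nabla p+\tilde k-\bar k\big).
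\]
Let $\bar u$ solve the homogeneous equation in $Q_r$ with the boundary values of $u$. By \eqref{osc}, $\langle\nabla(u-\bar u)\rangle_r\leq CNr^{1/4}$. Together with \eqref{lam} this yields
\[
\omega(\theta r)\leq C\theta\,\omega(r)+C\theta^{-d/2}Nr^{1/4},\qquad0<\theta\leq1/2 .
\]
Fix $\theta$ with $C\theta\leq\theta^{1/4}/2$ and iterate from $\omega(1)\leq CN$. We obtain $\omega(r)\leq CNr^{1/4}$ for all $r\leq1$.

Now $(\tilde A\nabla_\xi p-\tilde k)_1=-(v_1-n_0\cdot v')$ and $\nabla_{\xi'}p=\nabla_{x'}p+n_0\partial_{x_1}p$. By Step 1 and \eqref{osc},
\[
\langle\mathcal Zp-\bar k_1e_1-(-z_1,z')\rangle_r\leq CNr^{1/4}.
\]
As $x_0$ is arbitrary, Campanato's characterization of H\"older spaces gives $[z]_{C^{1/4}}\leq CN$. We also have $N\leq C(1+\|z\|_{L^\infty})$ by \eqref{UZ}, and $\|z\|_{L^2}\leq C$ by the energy estimate for $p$. Taking $r$ small in the elementary inequality
\begin{equation}\label{elem}
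\|f\|_{L^\infty}\leq r^{1/4}[f]_{C^{1/4}}+Cr^{-d/2}\|f\|_{L^2},\qquad 0<r\leq1,
\end{equation}
we conclude that $N+\|z\|_{C^{1/4}}\leq C$. Since $X$ is Lipschitz, \eqref{UZ} gives \eqref{holder}.

\emph{Step 4: the other two estimates.} In the variable $y$, the equation $\dv v=0$ and the identity $\partial_1\nabla'P=\nabla'\partial_1P$ read
\[
\partial_1Z_1=-\nabla'\cdot(\mu V'),\qquad\partial_1Z'=\nabla'(\mu G_1).
\]
With \eqref{UZ} they imply $|\partial_1U|\leq C(1+\mu|\nabla'U|)$, and \eqref{DU} follows.

Finally let $\varepsilon=\|Y(t)-Y(\tilde t)\|_{C^1}\leq1$. The area between the graphs of two increasing functions equals the area between the graphs of their inverses. Hence
\[
\|\eta(t)-\eta(\tilde t)\|_{L^1}=\|\psi(t)-\psi(\tilde t)\|_{L^1}\leq\varepsilon .
\]
Consequently $s$ and $n$ change by at most $C\varepsilon^{1/2}$ in $L^2$. Since $\nabla p$ is bounded, the energy estimate shows that the same is true of $\nabla p$, and thus of $z$. By \eqref{elem}, $z$ changes by at most $C\varepsilon^{\sigma_0}$ in $L^\infty$. The H\"older bound on $z$ and \eqref{UZ} now give \eqref{cont}.
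\end{proof}

By \eqref{F} and \eqref{cont},
\begin{equation}\label{Fclose}
\|F/w-F_0\|_{L^\infty}\leq C\kappa(t)^{\sigma_0},
\end{equation}
with $C$ independent of $\kappa_0\leq1/(4M)$. We fix $\kappa_0$ so that $C\kappa_0^{\sigma_0}\leq1/(2M)$.

\subsubsection{Bounds on $q(t)$ and on the low norms}

\begin{lemma}\label{le:low}
Assume \eqref{B1} and \eqref{B2} on $[0,T_1]$. Then $T_1\leq2M\delta$, and on this interval
\begin{align}
&-C\leq q'\leq-1/(2M)\quad\text{a.e.},\label{q}\\
&\|Y\|_{C^3}+\|w\|_{C^2}\leq Cq^{-0.54},\qquad\kappa\leq C\delta^{0.02}.\label{improved}
\end{align}
\end{lemma}

\begin{proof}
The function $q$ is Lipschitz. For almost every $t$, $q'$ is the value of $\partial_tJ=F/w$ at a minimum point of $J$. As long as $q\leq1/(2M)$, such a point lies in $\Omega$, by \eqref{B1}. Thus \eqref{c2} and \eqref{Fclose} give \eqref{q}. In particular $q\leq\delta$, $T_1\leq2M\delta$, and
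\begin{equation}\label{int}
\int_0^tq^{-\gamma}\,dt'\leq2M\int_{q(t)}^\delta r^{-\gamma}\,dr,\qquad\gamma>0 .
\end{equation}

From $B=a(X,S)V+h(X,S)$ we get
\begin{equation}\label{Bb}
\begin{gathered}
\|B\|_{C^1}\leq Cq^{-0.42},\qquad\|B\|_{C^2}\leq Cq^{-0.98},\\
\|B\|_{C^3}\leq C(q^{-1.54}+\|Y\|_{C^3}).
\end{gathered}
\end{equation}
Differentiating the equations for $Y$ and $w$ then yields
\[
|D_t\nabla^3Y|+|D_t\nabla^2w|\leq Cq^{-1.54}+Cq^{-0.42}\big(\|Y\|_{C^3}+\|w\|_{C^2}\big).
\]
Gronwall's lemma and \eqref{int} give the first bound in \eqref{improved}.

By \eqref{F}, it follows that
\[
\|F/w\|_{C^2}\leq C\big(1+\|V\|_{C^2}+\|V\|_{C^1}^2+\|Y\|_{C^3}+\|w\|_{C^2}\big)\leq Cq^{-0.98}.
\]
Let $f$ be a derivative of $Y$ or $J$ of order at most $2$, or of $w$ of order at most $1$. The equations, \eqref{B1} and \eqref{Bb} show that
\begin{equation}\label{Dtf}
|D_tf|\leq Cq^{-0.98}.
\end{equation}
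By \eqref{int}, $f$ varies by at most $C\delta^{0.02}$ along an integral curve of $D_t$. These curves move by at most $C\delta$, and $f(0)$ is Lipschitz by \eqref{c1}. Hence $\kappa\leq C\delta^{0.02}$.
\end{proof}

\subsubsection{Estimates on the high norms}

Set
\[
\ell=q^{0.52},\qquad\epsilon=q^{0.02}.
\]
Since $q\leq\delta_0$, any product $C_m\epsilon$ can be made as small as we wish. Note that $\ell\leq\epsilon$, and that $1$, $q^{-0.42}$ and $\ell^{-1}$ are all at most $\epsilon q^{-1}$. Define
\[
\|f\|_j^2=\sum_{|\alpha|\leq j}\ell^{2|\alpha|}\int|\partial^\alpha f|^2\mu\,dy,\qquad
(\|f\|_j^*)^2=\sum_{|\alpha|\leq j}\ell^{2|\alpha|}\int|\partial^\alpha f|^2\,\frac{dy}{\mu}.
\]
Then $\|f/\mu\|_0=\|f\|_0^*$ and $\|f\|_j^*\leq2q^{-1}\|f\|_j$. For $|\beta|+|\gamma|\leq j\leq m$ we have
\begin{align}
\ell^{|\beta|+|\gamma|}\|\partial^\beta f\,\partial^\gamma g\|_0
&\leq C_m\big(\|f\|_{L^\infty}\|g\|_j+\|g\|_{L^\infty}\|f\|_j\big),\label{P1}\\
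\ell^{|\beta|+|\gamma|}\|\partial^\beta f\,\partial^\gamma g\|_0^*
&\leq C_m\big(\|f\|_{L^\infty}\|g\|_j^*+\|g/\mu\|_{L^\infty}\|f\|_j\big).\label{P2}
\end{align}
If $\mathcal G$ is a fixed smooth function and $|f|\leq C$, we also have
\begin{equation}\label{P3}
\|\mathcal G(y,f)\|_j\leq C_m(1+\|f\|_j).
\end{equation}
Indeed, divide $\T^d$ into equal cubes of side between $\ell/2$ and $\ell$. By \eqref{slow}, $\mu$ varies by a bounded factor on each of them. Rescale each cube to unit size, apply the usual Moser inequalities, and sum the squares with the weights $\mu^{\pm1}$ frozen at the centers.

The quantities to be estimated are
\[
E=1+\|Y\|_m,\qquad E^*=\|\mu\|_{m-1}^*,\qquad W=\|U\|_m .
\]
In the next two lemmas it is essential that the constants in front of the leading terms do not depend on $m$.

\begin{lemma}\label{le:ell}
At any time at which \eqref{B1} holds and $q\leq\delta_0$,
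\begin{equation}\label{W}
W\leq Cq^{-1}E+C_m\|\nabla U\|_{L^\infty}(E+\ell E^*).
\end{equation}
\end{lemma}

\begin{proof}
Let $1\leq|\alpha|\leq m$, and set
\[
R_\alpha=|\partial^\alpha\psi|\,|\D U|+\sum_{0<\beta<\alpha}\binom{\alpha}{\beta}|\partial^{\alpha-\beta}U|\,|\D\partial^\beta\psi|,
\qquad\tilde R_\alpha=\partial^\alpha V+A\,\partial^\alpha G .
\]
We apply $\partial^\alpha$ to $\nabla P=(\nabla X)^TG=G+G_1\nabla\psi$, and multiply by $(\nabla X)^{-T}$. For the periodic function $\pi=\partial^\alpha P-G_1\partial^\alpha\psi$ this gives
\[
\D\pi=\partial^\alpha G-\partial^\alpha\psi\,\D G_1+\sum_{0<\beta<\alpha}\binom{\alpha}{\beta}\partial^{\alpha-\beta}G_1\,\D\partial^\beta\psi .
\]
In particular
\begin{equation}\label{curl}
|\D\pi-\partial^\alpha G|\leq R_\alpha .
\end{equation}

For $2\leq i\leq d$ let
\[
\{f,g\}_i=\partial_1f\,\partial_ig-\partial_if\,\partial_1g=\mu\,(\D_1f\,\D_ig-\D_if\,\D_1g).
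\]
The equation $\dv v=0$ means that for all periodic $f$,
\[
0=\int\mu\,V\cdot\D f\,dy=\int\Big(V\cdot\nabla f+\sum_{i\geq2}V_i\{\psi,f\}_i\Big)dy .
\]
Taking $f=\partial^\alpha\pi$ and integrating by parts, we find
\[
\int\mu\,\partial^\alpha V\cdot\D\pi\,dy
=-\sum_{0<\beta\leq\alpha}\binom{\alpha}{\beta}\sum_{i\geq2}\int\partial^{\alpha-\beta}V_i\,\{\partial^\beta\psi,\pi\}_i\,dy .
\]
In the term $\beta=\alpha$ we use
\[
\int V_i\{\partial^\alpha\psi,\pi\}_i\,dy=-\int\partial^\alpha\psi\,\{V_i,\pi\}_i\,dy .
\]
It follows that $|\int\mu\,\partial^\alpha V\cdot\D\pi\,dy|\leq C\|R_\alpha\|_0\|\D\pi\|_0$. By \eqref{curl}, $\partial^\alpha V=-A\D\pi+\tilde R_\alpha+O(R_\alpha)$. The ellipticity of $A$ therefore bounds $\|\D\pi\|_0$, and we obtain
\begin{equation}\label{Ualpha}
\|\partial^\alpha U\|_0\leq C\big(\|R_\alpha\|_0+\|\tilde R_\alpha\|_0\big),
\end{equation}
with $C$ independent of $\alpha$.

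We multiply by $\ell^{|\alpha|}$ and take the square sum over $\alpha$. By \eqref{DU}, the first term of $R_\alpha$ contributes at most $C(q^{-1}+\|\nabla U\|_{L^\infty})E$.

For $0<\beta<\alpha$ we use $|\D\partial^\beta\psi|\leq C(|\partial^\beta\mu|/\mu+|\partial^\beta\nabla'\psi|)$. Apply \eqref{P2} with $j=m-2$, $f=\ell\nabla U$ and $g=\ell\nabla\mu$. By \eqref{slow}, $\|g/\mu\|_{L^\infty}\leq C\epsilon$, so
\[
\ell^{|\alpha|}\|\partial^{\alpha-\beta}U\,\partial^\beta\mu\|_0^*\leq C_m\big(\ell\|\nabla U\|_{L^\infty}E^*+\epsilon W\big).
\]
Similarly, \eqref{P1} with $g=\ell\nabla^2\psi$ gives
\[
\ell^{|\alpha|}\|\partial^{\alpha-\beta}U\,\partial^\beta\nabla'\psi\|_0\leq C_m\big(\|\nabla U\|_{L^\infty}E+\ell W\big).
\]

Finally $\tilde R_\alpha=\partial^\alpha k-[\partial^\alpha,A]G$, with $k$ and $A$ evaluated at $(X,S)$. We use \eqref{P3}, and \eqref{P1} with $j=m-1$, $f=\ell\nabla(A(X,S))$ and $g=G$. This gives
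\[
\ell^{|\alpha|}\|\tilde R_\alpha\|_0\leq C_m(E+\ell W).
\]
Adding $\|U\|_0\leq C$, absorbing $C_m\epsilon W$ and using $C_m\leq q^{-1}$, we obtain \eqref{W}.
\end{proof}

\begin{lemma}\label{le:energy}
There is a constant $C_*>0$, independent of $m$ and $M'$, such that if \eqref{B1} and \eqref{B2} hold on $[0,T_1]$, then on this interval
\begin{equation}\label{poly}
W\leq C'q^{-C_*-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{B2} and \eqref{W},
\begin{equation}\label{W2}
W\leq Cq^{-1}E+C_m\epsilon E^* .
\end{equation}
Treating $\partial^\alpha B-a\,\partial^\alpha V$ as we treated $\tilde R_\alpha$, we also have
\begin{equation}\label{Bm}
\|B\|_m\leq CW+C_m(\ell W+E)\leq CW+C_mE .
\end{equation}
Equation \eqref{eqmu} and the bound $|F/\mu|+|\nabla B|\leq Cq^{-1}$ imply, for any smooth $f$,
\begin{equation}\label{basic}
\frac{d}{dt}\int f^2\mu^{\pm1}dy\leq2\int fD_tf\,\mu^{\pm1}dy+\frac Cq\int f^2\mu^{\pm1}dy .
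\end{equation}
Since $\ell$ decreases, its time derivative can be dropped from the estimates.

For $1\leq|\alpha|\leq m$, \eqref{eqY} gives
\[
D_t\partial^\alpha Y=\partial^\alpha(B_1,c(X,S))-\partial^\alpha B'\cdot\nabla'Y
-\sum_{0<\beta<\alpha}\binom{\alpha}{\beta}\partial^\beta B'\cdot\nabla'\partial^{\alpha-\beta}Y .
\]
The first two terms contribute at most $C\|B\|_m+C_mE$. To the sum we apply \eqref{P1} with $j=m-2$, $f=\nabla B$ and $g=\nabla^2Y$. It contributes at most $C_m(\|\nabla B\|_{L^\infty}E+\ell\|B\|_m)$. From \eqref{Bb} and \eqref{W2}--\eqref{basic} we deduce
\begin{equation}\label{E}
\frac{dE}{dt}\leq Cq^{-1}E+CW\leq Cq^{-1}E+C_m\epsilon E^* .
\end{equation}

For $|\alpha|\leq m-1$, \eqref{eqmu} shows that $D_t\partial^\alpha\mu-\partial^\alpha F$ is a sum of terms $\partial^\beta(\nabla B')\,\partial^\gamma\mu$ with $|\beta|+|\gamma|=|\alpha|$. By \eqref{P2} with $g=\mu$, they contribute at most
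\[
C_m\big(\|\nabla B\|_{L^\infty}E^*+\ell^{-1}\|B\|_m\big).
\]
By \eqref{F} and \eqref{P3},
\[
\|F\|_{m-1}^*\leq2q^{-1}\|F\|_{m-1}\leq C_mq^{-1}(W+\ell^{-1}E).
\]
Using \eqref{W2} and the smallness of $C_m\epsilon$, we find
\begin{equation}\label{Estar}
\frac{dE^*}{dt}\leq Cq^{-1}E^*+L_mq^{-2}E,
\end{equation}
where $L_m\geq1$ is a constant of type $C_m$.

The large constant $L_m$ does no harm, because $E^*$ enters \eqref{E} with a small factor. Let $\mathcal E=E+L_m^{-1}qE^*$, and take $\delta_0$ so small that $C_mL_m\epsilon\leq1$. Since $q$ decreases, \eqref{E} and \eqref{Estar} give
\[
\frac{d\mathcal E}{dt}\leq Cq^{-1}\mathcal E .
\]
By \eqref{int}, $\mathcal E\leq\mathcal E(0)(\delta/q)^{C_*}$ with $C_*=2MC$. By \eqref{c1},
\begin{equation}\label{init}
E(0)\leq C',\qquad E^*(0)\leq C'\delta^{-1/2}.
\end{equation}
Thus $\mathcal E(0)\leq C'$, and \eqref{W2} gives \eqref{poly}.
\end{proof}

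\subsubsection{Proof of \eqref{B1} and \eqref{B2}}

Put $m_*=m-d-1/4$. We now fix $m\geq d+5$ so large that
\begin{equation}\label{m}
0.52\,m+C_*+2\leq0.54\,m_* .
\end{equation}
This is possible because $C_*$ does not depend on $m$.

By Sobolev's inequality and \eqref{slow},
\[
\|U\|_{C^{m-d}}\leq C_m\|U\|_{H^m}\leq C_mq^{-0.52m-1/2}W .
\]
We interpolate between this bound and \eqref{holder}, and obtain
\begin{equation}\label{interp}
\|U\|_{C^j}\leq C_m\big(q^{-0.52m-1/2}W\big)^{(j-1/4)/m_*},\qquad j=1,2,3 .
\end{equation}
Therefore, whenever \eqref{poly} holds and $\delta_0$ is small enough,
\begin{equation}\label{B2better}
\|U\|_{C^j}\leq C'q^{-0.54(j-1/4)}\leq\tfrac12\,q^{-0.56(j-1/4)},\qquad j=1,2,3 .
\end{equation}

We first check \eqref{B2better} at $t=0$, where $\kappa=0$. By \eqref{W} and \eqref{init},
\[
W(0)\leq C'\big(\delta^{-1}+\|U(0)\|_{C^1}\big).
\]
Inserting this into \eqref{interp} with $j=1$ and using \eqref{m}, we get
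\[
\|U(0)\|_{C^1}\leq C'\delta^{-0.405}\big(1+\|U(0)\|_{C^1}\big)^{1/2}.
\]
Hence $\|U(0)\|_{C^1}\leq C'\delta^{-0.81}$ and $W(0)\leq C'\delta^{-1}$. So \eqref{poly} and \eqref{B2better} hold at $t=0$.

Let $T$ be the lifespan of the smooth solution. Let $T_*$ be the supremum of the times $T_1<T$ such that $\partial_1\eta>0$, \eqref{B1} and \eqref{B2} hold on $[0,T_1]$. Then $0<T_*\leq2M\delta$. On $[0,T_*)$, Lemmas \ref{le:low} and \ref{le:energy} give $\kappa\leq\kappa_0/2$ and \eqref{B2better}.

Suppose that $q$ had a positive limit at $T_*$. Then $s$ and $v$ would be bounded in $C^1$, so $T_*<T$ by Proposition \ref{local}. We also have $(\partial_1\eta)\circ X=1/\mu\geq1/C$. By continuity, the three conditions would hold beyond $T_*$, which is a contradiction. Thus $q(t)\to0$ as $t\to T_*$, and \eqref{q} gives
\begin{equation}\label{qT}
(T_*-t)/(2M)\leq q(t)\leq C(T_*-t).
\end{equation}

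It remains to read off the conclusions.

\begin{proof}[Proof of Theorem \ref{th:main}]
By \eqref{B1} and \eqref{holder}, $s$, $v$ and $\nabla p$ are bounded on $[0,T_*)$. By \eqref{slow}, \eqref{DU} and \eqref{B2}, $|\nabla s|+|\nabla v|\leq C/q$. At a minimum point of $J$,
\[
-(\dv b)\circ X=-\frac{F/w}{J}\geq\frac{1}{2Mq},
\]
while $|\dv b|\leq C(1+|\nabla s|)$. With \eqref{qT}, this shows that $T=T_*$, that a shock forms at this time, and that (ii) holds.

Let $\Xi(t,y)$ be the flow of $D_t$, and let $\sigma=0.02\,\sigma_0$. The function $F_0$ is bounded in $C^{1/4}$, and $|\Xi(t,y)-y|\leq C\delta$. For $y\in\Omega$, it follows from \eqref{c2}, \eqref{eqJ}, \eqref{Fclose} and \eqref{improved} that
\[
\lim_{t\to T}J(t,\Xi(t,y))=\mu_0(y)\Big[1+T\,(\dv b_0)(X_0(y))\,\big(1+O(\delta^\sigma)\big)\Big].
\]
The limit on the left exists uniformly in $y\in\T^d$ and differs from $\mu_0(y)$ by $O(\delta)$. It is nonnegative and vanishes at some point, which must lie in $\Omega$. Outside $\Omega$ we have $T|\dv b_0|\circ X_0\leq C\delta$. This proves (i).

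By \eqref{Dtf} and \eqref{improved}, $\|\partial_tY\|_{C^2}+\|\partial_tw\|_{C^1}\leq Cq^{-0.98}$, which is integrable. So $Y$ converges in $C^2$ and $w$ in $C^1$ as $t\to T$. The set $\Sigma$ is the set of critical values of $X(T)$. It is nonempty and compact, and it is null by Sard's theorem. Since $X_1(T)$ is nondecreasing in $y_1$, each point outside $\Sigma$ has exactly one preimage, at which $\mu(T)>0$. The inverse function theorem gives (iii).

For (iv), note first that $J$ converges in $C^2$. Indeed, its derivatives of order at most $2$, composed with $\Xi$, converge uniformly by \eqref{Dtf}. The maps $\Xi(t)^{-1}$ are uniformly Lipschitz by \eqref{Bb} and are annihilated by $D_t$, so they converge uniformly too.

By \eqref{improved}, $\nabla^2J\geq(2M)^{-1}I$ on the ball and $J\geq1/(2M)$ outside it, for all $t\leq T$. As $J(T)\geq0$, it has exactly one zero $y_*$. Thus $\Sigma=\{x_*\}$ with $x_*=X(T,y_*)$.

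On a segment parallel to $e_1$, contained in the ball and centered at $y$, we have
\[
J(y+re_1)+J(y-re_1)\geq r^2/(2M).
\]
Any segment $I$ parallel to $e_1$ with $|I|\leq1$ contains a segment of length $|I|/4$ lying inside or outside the ball. Therefore $\int_I\mu\,dy_1\geq|I|^3/C$. Since $\nabla'\psi$ is bounded, $X^{-1}$ is bounded in $C^{1/3}$, and so is $s$.

Finally, at $(T,y_*)$ we have $J=\partial_1J=0$, so
\[
X_1(T,y_*+re_1)-X_1(T,y_*)=\tfrac16\,(w\,\partial_1^2J)(T,y_*)\,r^3(1+o(1)).
\]
By \eqref{F}, $|F|\leq C(|\partial_1S|+\mu)$, while $F/w\leq-1/(2M)$ at $y_*$ for all $t<T$. Hence $\partial_1S(T,y_*)\neq0$, and \eqref{cusp} follows.
\end{proof}

\section{Variants I: stability of the breaking of planar waves}

In this section the coefficients do not depend on $x$, and $c=0$. Let $\bar s_0$ be a smooth periodic function of $x_1$. The first component of the corresponding velocity is the constant
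\begin{equation}\label{v1}
\bar v_1=\Big(\int_0^1\frac{dx_1}{A_{11}(\bar s_0)}\Big)^{-1}\int_0^1\frac{k_1(\bar s_0)}{A_{11}(\bar s_0)}\,dx_1 .
\end{equation}
Put $\bar b=a(\bar s_0)\bar v_1+h_1(\bar s_0)$, and define $\bar s$ by $\bar s(t,y_1+t\bar b(y_1))=\bar s_0(y_1)$. This is a smooth solution of a scalar conservation law, so the integrals in \eqref{v1} are conserved, and $\bar s$ solves \eqref{main}. If $\bar b$ is not constant, it breaks at $\bar T=-1/\min\partial_1\bar b$.

\begin{theorem}\label{th:planar}
\textup{(Rough version)} If a planar wave breaks, so do all nearby multidimensional solutions, at nearly the same time.

\textup{(Precise version)} Assume that $\bar b$ is not constant. There is an integer $m$ such that, for each $\varepsilon>0$, all smooth data in some $H^{m+1}(\T^d)$-neighborhood of $\bar s_0$ form a shock at a time $T$ with $|T-\bar T|\leq\varepsilon$. Conclusions \textup{(ii)} and \textup{(iii)} of Theorem \ref{th:main} hold on a final time interval.
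\end{theorem}

\begin{proof}
For $0<\delta\leq1/2$ let $t_1=(1-\delta)\bar T$. At time $t_1$ the planar solution is represented by $\psi_0=t_1\bar b(y_1)$ and $S_0=\bar s_0(y_1)$. We have
\[
\mu_0=1+t_1\partial_1\bar b,\qquad\min\mu_0=\delta,\qquad F_0=\partial_1\bar b .
\]
Where $\mu_0\leq1/2$, it follows that $F_0\leq-1/(2\bar T)$. We can thus choose $M\geq2$, then $m$ as in Theorem \ref{th:main}, and then $M'$, all independent of $\delta$, so that \eqref{c1} and \eqref{c2} hold strictly.

Fix $\delta\leq\delta_0$ with $(\bar T+2M)\delta\leq\varepsilon$. If $s_0$ is close to $\bar s_0$ in $H^{m+1}$, then by Proposition \ref{local} the solution reaches $t_1$, and $s(t_1)$ is close to $\bar s(t_1)$ in $H^m$. By Remark \ref{open}, Theorem \ref{th:main} applies to $s(t_1)$. A shock forms at a time $T\in(t_1,t_1+2M\delta]$.
\end{proof}

For example, take \eqref{BL} with $\phi=1$, $K=I$, $\mathbf d=e_1$, no gravity, and the quadratic mobilities
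\[
\lambda(s)=s^2+R(1-s)^2,\qquad f(s)=s^2/\lambda(s).
\]
Then $\bar v_1>0$, and $f'$ is not constant on any interval. Theorem \ref{th:planar} therefore applies to every nonconstant smooth $\bar s_0(x_1)$ and every viscosity ratio $R>0$. In the same way, it applies to every nonconstant smooth $\bar s_0(x_1)$ for Otto's equation.

\section{Variants II: point shocks in heterogeneous media}

We return to general coefficients. Let $\bar s$ be a smooth function on $\T^d$ and let $\bar v$ be its velocity. We call $\bar s$ genuinely nonlinear if the vector
\[
\Gamma=\partial_sa(x,\bar s)\,\bar v+\partial_sh(x,\bar s)
\]
is nonzero at some point. For \eqref{BL} without gravity, this means that $f''(\bar s)\bar v$ does not vanish identically.

\begin{theorem}\label{th:point}
Let $\bar s$ be genuinely nonlinear and let $\varepsilon>0$. There are an integer $m$ and a nonempty set of smooth data, open for the $H^m$ topology, with the following properties. Each datum satisfies $\|s_0-\bar s\|_{C^{1/3}}<\varepsilon$. Each solution forms a shock at a single point before time $\varepsilon$, and satisfies \textup{(i)--(iv)} of Theorem \ref{th:main}.
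\end{theorem}

\begin{proof}
After a translation and a permutation of the coordinates, we may assume $\Gamma_1(0)\neq0$. Let $\iota$ be its sign. Choose a smooth nonincreasing function $\varphi$ on $[0,\infty)$ with $\varphi(0)=1$, $\varphi'(0)<0$ and $\varphi=0$ on $[1,\infty)$. Put $\chi(y)=y_1\varphi(|y|^2)$. Then $\nabla\chi(0)=e_1$, the Hessian of $\partial_1\chi$ at $0$ is negative definite, and
\begin{equation}\label{chi}
1-\partial_1\chi(y)\geq C^{-1}\min(1,|y|^2).
\end{equation}
For $0<r,\delta<1/2$ let $\chi_r(y)=r\chi(y/r)$, extended periodically, and set
\[
\psi_0=-(1-\delta)\chi_r,\qquad S_0=\bar s\circ X_0-\iota\chi_r .
\]
Then $\min\mu_0=\mu_0(0)=\delta$ and $s_0=\bar s-\iota\,\chi_r\circ X_0^{-1}$.

By \eqref{chi}, the inverse of $y\mapsto y-(1-\delta)\chi(y)e_1$ is locally bounded in $C^{1/3}$, uniformly in $\delta$. Scaling gives $\|s_0-\bar s\|_{C^{1/3}}\leq Cr^{2/3}$. Schauder's estimate \cite[Theorem 8.32]{GT} for the difference of the two pressures then gives $\|v_0-\bar v\|_{C^{1/3}}\leq Cr^{2/3}$. Since $\nabla'\psi_0(0)=0$ and $\partial_1S_0(0)=-\iota+O(\delta)$, formula \eqref{F} yields
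\[
F_0(0)=-|\Gamma_1(0)|+O(r^{2/3}+\delta).
\]

Fix $r$ so small that $\|s_0-\bar s\|_{C^{1/3}}<\varepsilon$ and $F_0(0)\leq-|\Gamma_1(0)|/2$ for all small $\delta$. All derivatives of $(\psi_0,S_0)$ and the $C^{1/3}$ norm of $F_0$ are now bounded uniformly in $\delta$. By \eqref{chi}, the set $\{\mu_0\leq1/M\}$ shrinks to the origin as $M\to\infty$, again uniformly in $\delta$. For suitable $M$ and $M'$ independent of $\delta$, conditions \eqref{c1} and \eqref{c2} therefore hold strictly, and the hypothesis of (iv) holds. We take $\delta\leq\delta_0$ with $2M\delta<\varepsilon$, and conclude by Theorem \ref{th:main} and Remark \ref{open}.
\end{proof}

\end{document}
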